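# Hamilton-Jacobi method for zones of instability of a typical twist map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Invariant circles of an area-preserving twist map are expected to keep away from resonances. A way to measure how far is developed on the basis of the Hamilton-Jacobi equation, without assuming that the map is near integrable. It is shown that for any twist map and almost every potential analytic in a strip of half-width $\sigma$, the rotation numbers of all invariant circles obey $|q\omega-p|\ge cq^{-21}e^{-2\pi\sigma q}$. Thus every resonance opens a zone of instability of at least exponential width. As a consequence, Forni's analytic destruction theorem is extended from integrable to arbitrary twist maps.

**Contents.** 1 Introduction. 2 Twist map near a resonance. 3 Non-degeneracy of minimal periodic orbits. 4 Splitting problem. 5 Appendices.

## 1 Introduction

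Homotopically non-trivial invariant circles are the only obstruction to transport in an area-preserving twist map. Which of them survive a perturbation depends on the arithmetic of the rotation number $\omega$. Let
$$\gamma(\omega)=\limsup_{q\to\infty}\frac1q\log\frac1{\operatorname{dist}(q\omega,\mathbb Z)}.$$
For irrational $\omega$ with convergents $p_n/q_n$ this equals $\limsup q_n^{-1}\log q_{n+1}$. If $\omega$ is a Brjuno number, so that $\gamma(\omega)=0$, the corresponding circle of an integrable map survives small analytic perturbations [Gen].

In the opposite direction, Mather [M1] proved that a circle with a given Liouville rotation number can be removed from *any* smooth twist map by a $C^\infty$-small perturbation; see also [CC]. His proof uses bump functions. Forni [Fo] obtained destruction by analytic perturbations when $\gamma(\omega)>0$, starting from an *integrable* map. Later analytic results concern integrable maps as well. Bounemoura [Bo] showed that the Brjuno condition is necessary for persistence of an analytically linearizable circle, and [Wa], [LW] give quantitative forms of converse KAM theory. For a general analytic twist map, the counterpart of Mather's theorem appears to have remained open.

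A related question concerns a single map and all its circles at once: how wide is the interval around $p/q$ which their rotation numbers avoid? The width depends on the splitting of the separatrices of the resonance, which is exponentially small. It has been studied for special families and near-integrable limits [Gel], [Tr]. Genericity theorems such as [Ze], [BFLS] treat infinitely many resonances, but are qualitative.

This paper gives a lower bound for the width at all resonances, for almost every analytic perturbation of an arbitrary twist map. The analytic counterpart of Mather's theorem follows for all the numbers of Forni's class. Non-Brjuno numbers with $\gamma(\omega)=0$ are not covered.

The Hamilton-Jacobi viewpoint is that of Rudnev's treatment of a simple resonance [Ru], which builds on Sauzin [Sa]. There the invariant manifolds are global solutions of the Hamilton-Jacobi equation, the separatrix is parameterized by a time-map sending the saddle to infinity, and the splitting is the oscillation of one scalar potential. Analogues of these ingredients appear below without a normal form. An invariant circle supplies a global solution of the Hamilton-Jacobi equation. If its rotation number is too close to $p/q$, the time-map shows that its energy above the resonance is exponentially small. This makes the splitting potential flatter than a typical map allows.

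Several other ideas are borrowed. Passing from a periodic orbit to its heteroclinics, and using hyperbolicity to approach the latter exponentially fast, is the scheme of [M1], [Fo]. Concavity of the minimal action in the potential is Mañé's tool [Mn], and a second order argument of this kind gives hyperbolicity of random minimizers in [KZ]. The additional point here is a *monotone* trigonometric test function. It spares one any control of distortion along the circle, which for a general map is not available.

Section 2 fixes the model and states the main result, Theorem 1. Section 3 proves that the minimal periodic orbits of a typical map are quantitatively non-degenerate, Theorem 2. Section 4 is deterministic: it converts non-degeneracy into the estimate of Theorem 3 and concludes the proof. Two elementary propositions are left to the appendices.

## 2 Twist map near a resonance

### 2.1 Preliminaries

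**Generating functions.** Let $\mathcal H$ be the class of $H\in C^2(\mathbb R^2)$ such that $H(x+1,x'+1)=H(x,x')$ and, for some $C_0\ge1$,
$$\partial_{12}H\le -C_0^{-1},\qquad |\partial_{11}H|,\ |\partial_{12}H|,\ |\partial_{22}H|\le C_0. \tag{2.1}$$
The relations $y=-\partial_1H(x,x')$, $y'=\partial_2H(x,x')$ define a twist map of the cylinder $\mathbb R/\mathbb Z\times\mathbb R$.

An *invariant circle* is always homotopically non-trivial. By Birkhoff's theorem [He] it is a graph. The dynamics on it lifts to an increasing homeomorphism $G$ of $\mathbb R$, commuting with integer shifts, such that
$$\partial_2H(G^{-1}x,x)+\partial_1H(x,Gx)=0. \tag{2.2}$$
Conversely, every such $G$ defines an invariant circle. Its rotation number is that of $G$.

**Minimal configurations.** For coprime $p\in\mathbb Z$, $q\ge1$, let $P_{p,q}$ be the set of real sequences with $y_{j+q}=y_j+p$, and let $A(y)=\sum_{j=0}^{q-1}H(y_j,y_{j+1})$. A sequence is *minimal* if each finite segment minimizes the action with its ends fixed. The following facts are classical [Ba].

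1. $A$ attains its minimum on $P_{p,q}$. Every minimizer $x^-$ is minimal, and $x^-_{j+i}-l>x^-_j$ if and only if $ip-lq>0$.
2. $A(y\vee z)+A(y\wedge z)\le A(y)+A(z)$, where $\vee,\wedge$ are the termwise maximum and minimum.
3. Two distinct minimal sequences cross at most once. If they agree at some index, they cross there.

The points $x_j^-+\mathbb Z$ cut the line into closed intervals, called *gaps*. Choose $0\le i<q$ and $l$ with $ip-lq=1$, and put
$$x_j^+=x^-_{j+i}-l. \tag{2.3}$$
Then $x^+$ is also a minimizer, and $[x_j^-,x_j^+]$, $0\le j<q$, are the $q$ distinct gaps modulo $1$. Replacing $x^-$ by a translate, one can make any given gap equal to $[x_0^-,x_0^+]$.

**Notation:**

N.1. The letters $C$ and $c$ denote large and small positive constants, which may change from line to line. They never depend on $p,q$ or on the invariant circle.

N.2. $\mathfrak B_\sigma$ is the Banach space of $1$-periodic functions, real on $\mathbb R$, bounded and holomorphic for $|\Im x|<\sigma$, with the supremum norm.

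### 2.2 Instability problem

**Model statement:** *Let $h\in\mathcal H$ be arbitrary, $\varepsilon>0$, and $H(x,x')=h(x,x')+V(x)$, where*
$$V(x)=\sum_{k\ge1}\rho_k(a_k\cos2\pi kx+b_k\sin2\pi kx).$$
*The coefficients $a_k,b_k$ are independent and uniformly distributed in $[-1,1]$. One of the following holds:*

*(A) $\rho_k=\varepsilon k^{-2}e^{-2\pi\sigma k}$ with $\sigma>0$;*

*(S) $\rho_k=\varepsilon k^{-s}$ with $s>3$.*

In both cases $H\in\mathcal H$. In case (A) the series converges in $\mathfrak B_\sigma$, and its norm is at most $C\varepsilon$.

**Theorem 1.** *For almost every $V$ and every $R>0$ there is $c>0$ with the following property. If $H$ has an invariant circle with rotation number $\omega\in[-R,R]$, then for all $p\in\mathbb Z$ and $q\ge1$*
$$|q\omega-p|\ \ge\ \begin{cases}c\,q^{-21}e^{-2\pi\sigma q}&\text{in case (A)},\\ c\,q^{-s-19}&\text{in case (S)}.\end{cases} \tag{2.4}$$
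*In case (A), moreover, the invariant probability measure $\mu$ of $G$ satisfies*
$$\mu(J)\ge\frac{\gamma(\omega)}{2\pi\sigma}\,|J|\quad\text{for every arc }J. \tag{2.5}$$

**Corollary 1.1.** *Let $h\in\mathcal H$ and $\gamma(\omega)>2\pi\sigma$. The potentials $V\in\mathfrak B_\sigma$ for which $h+V$ has no invariant circle with rotation number $\omega$ form an open and dense set.*

`Proof:` For density near $V_0$, apply Theorem 1 to $h+V_0$ with $\varepsilon$ small. For openness, let $V_n\to V$, where $h+V_n$ has a circle $G_n$ with rotation number $\omega$. The maps $G_n^{\pm1}$ are uniformly Lipschitz by Lemma 4.1 below, and $|G_n(0)-\omega|\le1$. A subsequence therefore converges to a solution of (2.2) for $h+V$, with the same rotation number. $\Box$

`Remark 2.1:` The function $h$ need not be analytic. A twist map given only on a compact annulus has a generating function which extends to a member of $\mathcal H$ [MF], so (2.1) is no restriction. Since $h$ is arbitrary, the conclusion in case (A) is prevalent in $\mathfrak B_\sigma$ in the sense of [HSY].

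`Remark 2.2:` Estimate (2.4) gives an interval around each $p/q$ containing no rotation number of an invariant circle. Any two Aubry-Mather sets with rotation numbers in it are then connected by an orbit [M2]. By (2.5), a circle of a typical analytic map which has a wandering arc or a singular invariant measure must have $\gamma(\omega)=0$.

`Remark 2.3:` The exponential in (2.4) cannot be replaced by $e^{-o(q)}$. Given a positive $\psi(q)=o(q)$ tending to infinity, let the partial quotient following $q_n$ be $\lceil e^{2\psi(q_n)}\rceil$ along a sparse sequence of indices, and $1$ otherwise. The result is a Brjuno number, whose circle persists when $h=\frac12(x'-x)^2$ and $\varepsilon$ is small [Gen]. Optimality of the constant $2\pi\sigma$ is not claimed.

## 3 Non-degeneracy of minimal periodic orbits

### 3.1 Set-up and statement of Theorem 2

**Definition 1.** Let $\phi:(0,1]\to(0,1]$ be non-decreasing. A function $H\in\mathcal H$ is *$(R,\phi)$-non-degenerate* if for all coprime $p,q$ with $|p/q|\le R$, every minimizer $x^-\in P_{p,q}$ and every $y\in P_{p,q}$,
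$$A(y)-A(x^-)\ge q^{-4}\phi(w)\,d^2. \tag{3.1}$$
Here $d\le w$ are the distances from $y_0$ to the two ends of a gap of $x^-$ containing it.

**Theorem 2.** *Under the Model statement, for almost every $V$ and every $R$ there is $c>0$ such that $H$ is $(R,\phi)$-non-degenerate with*
$$\phi(w)=c\,w^{12}\min_{k\le\lceil1/w\rceil}\rho_k. \tag{3.2}$$

`Remark 3.1:` The exponentially small factor in (3.1) is governed by the length of the gap, while the period enters only as a power. The theorem will be applied twice, the second time to a very long orbit with a comparatively wide gap.

### 3.2 Proof of Theorem 2

It suffices to consider integer $R$. Fix $p,q,k$, let $e$ be $\cos2\pi kx$ or $\sin 2\pi kx$, and write $m_e(y)=\sum_{j=0}^{q-1}e(y_j)$. Freeze all the coefficients of $V$ except the coefficient $t\in[-\rho_k,\rho_k]$ of $e$. The action is affine in $t$, with slope $m_e$ bounded by $q$.

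Let $\theta>0$ and apply Proposition A.1 with $K=q^4k^2/(\theta\rho_k)$. Outside an event of probability at most $C\theta q^{-3}k^{-2}$, every minimizer $x^-$ and every $y\in P_{p,q}$ satisfy
$$A(y)-A(x^-)\ge\frac{\theta\rho_k}{2q^4k^2}\,|m_e(y)-m_e(x^-)|^2. \tag{3.3}$$
There are at most $(2R+1)q$ values of $p$ for each $q$, so these probabilities sum to at most $CR\theta$. Hence for almost every $V$ there is $\theta>0$ for which all the inequalities (3.3) hold. Fix such $V$ and $\theta$.

Let $T$ be a real trigonometric polynomial of degree $D$. Its cosine and sine coefficients are bounded by $2\sup|T|$, so (3.3) gives
$$\Big|\sum_{j=0}^{q-1}\big(T(y_j)-T(x_j^-)\big)\Big|^2\le\frac{CD^4q^4\sup|T|^2}{\theta\min_{k\le D}\rho_k}\,\big(A(y)-A(x^-)\big). \tag{3.4}$$

Now let $y_0\in[x_0^-,x_0^+]$. By fact 2 and the minimality of $x^\pm$, replacing $y$ by $(y\vee x^-)\wedge x^+$ does not increase $A$. It does not change $y_0$ either. So one may assume $x^-\le y\le x^+$.

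Suppose $d=y_0-x_0^-$, and let $J=(y_0,x_0^+)$, which has length $w$. Proposition B.1 gives $T$ of degree $\lceil1/w\rceil$ with $|T|\le Cw^{-4}$ and $T'\ge1$ outside $J+\mathbb Z$. None of the intervals $[x_j^-,y_j]$, $0\le j<q$, meets $J+\mathbb Z$. Therefore
$$\sum_{j=0}^{q-1}\big(T(y_j)-T(x_j^-)\big)\ge\sum_{j=0}^{q-1}(y_j-x_j^-)\ge d,$$
and (3.4) yields (3.1) with (3.2).

If instead $d=x_0^+-y_0$, take $J=(x_0^-,y_0)$ and compare $y$ with $x^+$. The sums of $T$ over $x^+$ and $x^-$ are equal, so the conclusion is the same. $\Box$

## 4 Splitting problem

Throughout this section, until the conclusion, $H\in\mathcal H$ is $(R+2,\phi)$-non-degenerate, and
$$\phi(w)\ge e^{-\tau/w} \tag{4.1}$$
for some $\tau>0$. An invariant circle $G$ with rotation number $\omega$ is fixed. Constants depend on $C_0$ and $\tau$ only.

### 4.1 Preliminaries

**Hamilton-Jacobi equation.** The circle is the graph of $u'$, where $u'(x)=-\partial_1H(x,Gx)=\partial_2H(G^{-1}x,x)$. The next lemma is classical. It says that $u$ is a global solution of
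$$u(x')=\alpha+\min_x\,[u(x)+H(x,x')].$$

**Lemma 4.1.** *The maps $G^{\pm1}$ are Lipschitz with constant $L=2C_0^2$. For a suitable $\alpha\in\mathbb R$, the function $\ell(x,x')=H(x,x')+u(x)-u(x')+\alpha$ satisfies*
$$c\,(x'-Gx)^2\le\ell(x,x')\le C\,(x'-Gx)^2. \tag{4.2}$$

`Proof:` Subtracting (2.2) at two points $x<\tilde x$ and using (2.1) gives
$$(G\tilde x-Gx)+(G^{-1}\tilde x-G^{-1}x)\le2C_0^2(\tilde x-x).$$
The Lipschitz function $\ell(x,Gx)$ has zero derivative almost everywhere, so it vanishes for a suitable $\alpha$. Finally,
$$\partial_2\ell(x,x')=\partial_2H(x,x')-\partial_2H(G^{-1}x',x').$$
This has the sign of $x'-Gx$ and is comparable to it. Integration from $Gx$ to $x'$ gives (4.2). $\Box$

In particular, orbits of $G$ are minimal. For a periodic sequence $y$, let $\mathcal E(y)\ge0$ be the sum of $\ell(y_j,y_{j+1})$ over one period. As $u(x+1)-u(x)$ is constant, so is $\mathcal E-A$ on each $P_{p,q}$.

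**Localization near the resonance.** Fix coprime $p,q$ with $|p/q|\le R+1$ and a minimizer $x^-$. Let $[a,b]=[x_0^-,x_0^+]$ be its longest gap, of length $g\ge1/q$. Put
$$\beta=q\omega-p,\qquad \tilde G=G^q-p,\qquad \Delta(x)=\tilde Gx-x,\qquad E=\mathcal E(x^-).$$
The number $E$ is the energy of the circle above the resonance. The function $\Delta$ takes the place of the separatrix function of [Ru].

Let $d(x)=\min(x-a,b-x)$ and
$$r=\frac1{2q^2},\qquad m=\min\Big\{\phi\Big(\frac g{1+g}\Big),\ \phi\Big(\frac g2\Big)^{1/2}\Big\},\qquad \lambda=\frac{c_1\sqrt m}{q^2},\qquad \Lambda=\frac{q^2}\lambda, \tag{4.3}$$
where $c_1\le1/2$ is a small constant. Note that $q\le\Lambda$ and $\log(1/\lambda)\le\Lambda$.

**Lemma 4.2.** *For $x\in[a,b]$,*
$$|\Delta(x)|\ge c\sqrt E,\qquad|\Delta(x)|\ge\lambda^2d(x),\qquad|\Delta(x)|\ge\lambda\, d(x)\ \text{ if }d(x)\le r. \tag{4.4}$$

`Proof:` Extend $x,Gx,\dots,G^{q-1}x$ to $y\in P_{p,q}$. Only the last step contributes to $\mathcal E(y)$. By (4.2) and (3.1),
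$$C\Delta(x)^2\ge\mathcal E(y)\ge E+q^{-4}\phi(g-d(x))\,d(x)^2.$$
One always has $g-d(x)\ge g/2$. If $d(x)\le r$, then $g-d(x)\ge g/(1+g)$, because $r\le g^2/2$. The claim follows for small $c_1$. $\Box$

If $\beta\ne0$, then $\Delta$ has the sign of $\beta$ everywhere, and $E>0$. If $\beta=0$, then $G$ has an orbit in $P_{p,q}$. Thus $E=0$ and $x^\pm$ are orbits of $G$, while $\Delta$ has a constant sign in $(a,b)$ by (4.4).

The hypotheses are invariant under the reflection $x\to-x$. So one may assume that $\beta\ge0$ and $\Delta>0$ in $(a,b)$. Then for all $j$
$$0\le Gx_j^\pm-x_{j+1}^\pm\le C\sqrt E. \tag{4.5}$$
The upper bound is (4.2). The lower one is an equality if $\beta=0$. If $\beta>0$, the orbit of $x_j^\pm$ under $G$ meets $x^\pm$ at the index $j$ and eventually lies above it, so fact 3 applies.

### 4.2 Splitting theory

**Time-map.** The passage through the gap takes a time only logarithmic in the energy. This has the following consequence.

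**Lemma 4.3.** *There is $C_1$ such that if $M\ge1$ and*
$$\beta\le\frac{\lambda^2}{2C_1Mq^3}, \tag{4.6}$$
*then $E\le e^{-M\Lambda}$.*

`Proof:` Suppose $\beta>0$, for otherwise $E=0$. Let $n$ be the least integer with $\tilde G^na\ge b$, and follow the orbit of $a$ by means of (4.4).

The first step has length at least $c\sqrt E$. In $[a,a+r]$ each step multiplies the distance to $a$ by at least $1+\lambda$. In $[a+r,b-r]$ each step has length at least $\lambda^2r$. In $[b-r,b]$ each step multiplies the distance to $b$ by at most $1-\lambda$, unless it passes $b$. Once this distance is below $c\sqrt E$, the next step does pass $b$. Therefore
$$n+1\le C_1\big(\lambda^{-1}\log^+(1/E)+q^2\lambda^{-2}\big). \tag{4.7}$$

On the other hand, $G^{nq}a\ge x_i^--l+np$ by (2.3). Apply $G^{q-i}$ and use (4.5) to get
$$G^{(n+1)q-i}a\ge a+(n+1)p-l.$$
Hence $\omega\ge\frac{(n+1)p-l}{(n+1)q-i}$. Since $ip-lq=1$, this implies $n+1\ge1/(q\beta)$. Together with (4.6) and (4.7), it gives $\log^+(1/E)\ge Mq^2/\lambda$. $\Box$

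**Splitting potential.** Let $M\ge10$ and
$$N=\lceil Mq^2/\lambda^2\rceil,\qquad q'=(2N+1)q-i,\qquad p'=(2N+1)p-l.$$
Then
$$qp'-pq'=1,\qquad|p'/q'|\le R+2,\qquad q'\le Me^{C\Lambda}. \tag{4.8}$$
Sequences in $P_{p',q'}$ serve as truncated heteroclinics from $x^-$ to $x^+$. Define the *splitting potential* on $I=[a+r/2,a+r]$ by
$$\mathfrak S(x)=\inf\{\mathcal E(y):\ y\in P_{p',q'},\ y_0=x\}.$$
In the next two lemmas $M$ exceeds a constant depending only on $C_0$ and $\tau$.

**Lemma 4.4.** *If $E\le e^{-M\Lambda}$, then $\mathfrak S\le e^{-M\Lambda/2}$ on $I$.*

`Proof:` Let $x\in I$ and $\delta=e^{-\lambda N/2}\le e^{-M\Lambda/2}$. By (4.4), $\tilde G^{-N}x-a\le(1+\lambda)^{-N}$. The forward orbit reaches $[b-r,\infty)$ within $\lceil2/(\lambda^2r)\rceil\le N/2$ steps, whence $b-\tilde G^Nx\le(1-\lambda)^{N/2}$. An orbit which has left $[a,b]$ does not return, by (4.5). Thus
$$\tilde G^{-N}x-a\le\delta,\qquad b-\tilde G^Nx\le\delta. \tag{4.9}$$

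Let $v_j$ be the median of the three numbers $x_j^-,\ G^jx,\ x_j^+$. Then $v_0=x$. Since $G$ is increasing, $Gv_j$ is the median of $Gx_j^-,\ G^{j+1}x,\ Gx_j^+$. So (4.5) gives
$$|v_{j+1}-Gv_j|\le C\sqrt E.$$

Put $n_0=-Nq$ and $n_1=(N+1)q-i$, so that $n_1-n_0=q'$. By (4.9), $0\le v_{n_0}-x^-_{n_0}\le\delta$. By (4.5), $x^+_{n_1}\le G^{q-i}b+Np$, and so (4.9) also gives $0\le x^+_{n_1}-v_{n_1}\le L^q\delta$.

In the segment $v_{n_0},\dots,v_{n_1}$ replace the two ends by
$$x^-_{n_0}=a-Np,\qquad x^+_{n_1}=a+(N+1)p-l.$$
These differ by $p'$, so the new segment extends to $y\in P_{p',q'}$ with $y_0=x$. By (4.2) and (4.8),
$$\mathcal E(y)\le C(q'E+L^{2q}\delta^2)\le Me^{-(M-C)\Lambda},$$
which is at most $e^{-M\Lambda/2}$ for large $M$. $\Box$

**Lemma 4.5.** *If $E\le e^{-M\Lambda}$, then $\sup_I\mathfrak S\ge M^{-4}e^{-C\Lambda}$, with $C$ independent of $M$.*

`Proof:` Let $z$ be a minimizer in $P_{p',q'}$ and $Z=\{z_j\}+\mathbb Z$. By Lemma 4.4, $\mathcal E(z)\le e^{-M\Lambda/2}$. Hence $|z_{j+1}-Gz_j|\le Ce^{-M\Lambda/4}$, and for large $M$
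$$|z_{j+q}-p-\tilde Gz_j|\le CqL^qe^{-M\Lambda/4}\le\lambda r/4. \tag{4.10}$$
By (4.8) and (2.3), $z_{j+q}-p$ is the successor of $z_j$ in $Z$.

It follows that $I$ contains an open interval of length $\lambda r/4$ free of $Z$. This is clear if $Z$ misses $[a+r/2,a+3r/4]$. Otherwise take a point of $Z$ there. At this point $\Delta\ge\lambda r/2$, so by (4.10) its successor is at least $\lambda r/4$ away.

Let $x$ be the midpoint of the free interval. Both ends of the gap of $z$ containing $x$ lie at a distance at least $\lambda r/8=1/(16\Lambda)$ from it. Apply (3.1) to $p'/q'$, and use (4.1) and $\mathcal E(z)\ge0$:
$$\mathfrak S(x)\ge(q')^{-4}e^{-16\tau\Lambda}(16\Lambda)^{-2}.$$
The claim follows from (4.8). $\Box$

**Theorem 3.** *Under the assumptions of this section, with $m$ defined by (4.3),*
$$|q\omega-p|\ge c\,q^{-7}m. \tag{4.11}$$

`Proof:` Fix $M$ so large that Lemmas 4.4 and 4.5 apply and $e^{-M\Lambda/2}<M^{-4}e^{-C\Lambda}$ for all $\Lambda\ge1$. Their conclusions are then incompatible, so $E>e^{-M\Lambda}$. By Lemma 4.3, inequality (4.6) fails. Since $\lambda^2=c_1^2q^{-4}m$, this is (4.11). $\Box$

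### Conclusion of the proof of Theorem 1

Let $V$ satisfy Theorem 2, applied with $R+2$. Then
$$\phi(w)\ge c\,w^{14}e^{-2\pi\sigma/w}\ \text{ in case (A)},\qquad\phi(w)\ge c\,w^{s+12}\ \text{ in case (S)}.$$
In both cases (4.1) holds for some $\tau$. Constants may now depend on $V$ and $R$.

It suffices to prove (2.4) for coprime $p,q$ with $|p/q|\le R+1$. Since $g\ge1/q$, Theorem 3 gives the bound $cq^{-s-19}$ in case (S). In case (A) it gives
$$|q\omega-p|\ge c\,q^{-21}e^{-2\pi\sigma/g}, \tag{4.12}$$
which implies (2.4). In particular $\omega$ is irrational, so $\mu$ is unique and has no atoms.

To prove (2.5), suppose $\gamma(\omega)>0$, and let $p/q$ run over reduced fractions realizing the upper limit which defines it. Then $q\beta\to0$. By reflection, take $\beta>0$.

The distribution function $\vartheta$ of $\mu$, lifted to $\mathbb R$, satisfies $\vartheta\circ G=\vartheta+\omega$. By (4.5),
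$$\vartheta(x^-_{j+q})\le\vartheta(x^-_{j+i})+(q-i)\omega.$$
Hence every gap has measure
$$\vartheta(x_j^+)-\vartheta(x_j^-)\ge p-l-(q-i)\omega\ge\frac1q-\beta.$$
An arc $J$ therefore contains at most $1+(1+o(1))q\mu(J)$ points of the minimizer, and
$$\frac1g\le\frac{2+(1+o(1))\,q\mu(J)}{|J|}.$$
Substitute this into (4.12), take logarithms, divide by $q$ and pass to the limit. The result is $\gamma(\omega)\le2\pi\sigma\mu(J)/|J|$. $\Box$

## 5 Appendices

### A Minima of affine families

**Proposition A.1.** *Let $A_t(y)=A_0(y)+t\,m(y)$ be functions on a set, with $|m|\le q$ and $A_0$ bounded below. Let $K>0$. Outside a set of $t\in\mathbb R$ of Lebesgue measure at most $Cq/K$, every minimizer $x$ of $A_t$ and every $y$ satisfy*
$$A_t(y)-A_t(x)\ge\frac{|m(y)-m(x)|^2}{2K}.$$

`Proof:` The function $f(t)=\inf A_t$ is concave and $q$-Lipschitz, so $\nu=-f''$ is a positive measure of mass at most $2q$. By the Hardy-Littlewood inequality, outside a set of measure $Cq/K$ one has $\nu([t-\zeta,t+\zeta])\le K\zeta$ for all $\zeta>0$. At such $t$ the function $f$ is differentiable, and
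$$f(t+\zeta)\ge f(t)+\zeta f'(t)-K\zeta^2/2,\qquad\zeta\in\mathbb R.$$
If $x$ minimizes $A_t$, then $f(t+\zeta)\le f(t)+\zeta m(x)$, whence $f'(t)=m(x)$. Since $A_t(y)+\zeta m(y)\ge f(t+\zeta)$,
$$A_t(y)-A_t(x)\ge\zeta\,(m(x)-m(y))-K\zeta^2/2.$$
It remains to maximize over $\zeta$. $\Box$

### B A trigonometric sawtooth

**Proposition B.1.** *Let $J$ be an open interval of length $w\le1$. There is a real trigonometric polynomial $T$ of degree $D=\lceil1/w\rceil$ such that $T'\ge1$ outside $J+\mathbb Z$ and $|T|\le Cw^{-4}$.*

`Proof:` Take $J=(-w/2,w/2)$. Let $s_j=\sin\frac{\pi j}{D+1}$, and let $F(x)=\sum_{j=1}^Ds_je^{2\pi\sqrt{-1}\,jx}$ be Fejér's extremal polynomial [Fe]. The identity $s_{j-1}+s_{j+1}=2s_j\cos\frac\pi{D+1}$ gives
$$\int_0^1|F|^2\cos2\pi x\,dx=\cos\frac\pi{D+1}\int_0^1|F|^2dx.$$
The polynomial $Q=(\cos2\pi x-\cos\pi w)|F|^2$ has degree $D$ and is non-positive outside $J+\mathbb Z$. Since $w-\frac1{D+1}\ge w^2/2$, its mean value satisfies
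$$\langle Q\rangle=\Big(\cos\frac\pi{D+1}-\cos\pi w\Big)\sum s_j^2\ge cw^3\sum s_j^2.$$
Also $|Q|\le2D\sum s_j^2$. Let $T$ be the primitive of $1-Q/\langle Q\rangle$ with zero mean. It has the required properties. $\Box$

## References

[Ba] V. Bangert, Mather sets for twist maps and geodesics on tori, *Dynamics Reported* 1 (1988), 1–56.

[BFLS] I. Baldomá, A. Florio, M. Leguil, T. M.-Seara, Chaoticity of generic analytic convex billiards, arXiv:2605.19897.

[Bo] A. Bounemoura, Some remarks on the optimality of the Bruno-Rüssmann condition, *Bull. Soc. Math. France* 147 (2019), 341–353.

[CC] Q. Chen, C.-Q. Cheng, Regular dependence of the Peierls barriers with respect to perturbations, *J. Differential Equations* 262 (2017), 4700–4723.

[Fe] L. Fejér, Über trigonometrische Polynome, *J. Reine Angew. Math.* 146 (1916), 53–82.

[Fo] G. Forni, Analytic destruction of invariant circles, *Ergodic Theory Dynam. Systems* 14 (1994), 267–298.

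[Gel] V. Gelfreich, A proof of the exponentially small transversality of the separatrices for the standard map, *Comm. Math. Phys.* 201 (1999), 155–216.

[Gen] G. Gentile, Invariant curves for exact symplectic twist maps of the cylinder with Bryuno rotation numbers, *Nonlinearity* 28 (2015), 2555–2585.

[He] M. Herman, Sur les courbes invariantes par les difféomorphismes de l'anneau, vol. 1, *Astérisque* 103–104 (1983).

[HSY] B. Hunt, T. Sauer, J. Yorke, Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces, *Bull. Amer. Math. Soc.* 27 (1992), 217–238.

[KZ] K. Khanin, K. Zhang, Hyperbolicity of minimizers and regularity of viscosity solutions for a random Hamilton-Jacobi equation, *Comm. Math. Phys.* 355 (2017), 803–837.

[LW] Y. Liu, L. Wang, Herman's converse KAM mechanism revisited, arXiv:2512.03313.

[M1] J. Mather, Destruction of invariant circles, *Ergodic Theory Dynam. Systems* 8* (1988), 199–214.

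[M2] J. Mather, Variational construction of orbits of twist diffeomorphisms, *J. Amer. Math. Soc.* 4 (1991), 207–263.

[MF] J. Mather, G. Forni, Action minimizing orbits in Hamiltonian systems, *Lecture Notes in Math.* 1589 (1994), 92–186.

[Mn] R. Mañé, Generic properties and problems of minimizing measures of Lagrangian systems, *Nonlinearity* 9 (1996), 273–310.

[Ru] M. Rudnev, Hamilton-Jacobi method for a simple resonance, arXiv preprint, May 2003.

[Sa] D. Sauzin, A new method for measuring the splitting of invariant manifolds, *Ann. Sci. École Norm. Sup.* 34 (2001), 159–221.

[Tr] D. Treschev, Width of stochastic layers in near-integrable two-dimensional symplectic maps, *Physica D* 116 (1998), 21–43.

[Wa] L. Wang, Quantitative destruction of invariant circles, arXiv:2109.08785.

[Ze] E. Zehnder, Homoclinic points near elliptic fixed points, *Comm. Pure Appl. Math.* 26 (1973), 131–182.
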